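\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,titlesec}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathrm D}
\newcommand{\sH}{\mathscr H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sg}{\mathsf s}
\newcommand{\Hi}{\mathsf H}
\newcommand{\im}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

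\title{\Large\textbf{NONLINEAR INSTABILITY OF THE LAMB-CHAPLYGIN DIPOLE}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract.} We prove that the Lamb-Chaplygin dipole is orbitally unstable for the two-dimensional Euler equations, even modulo translations, rotations and both scalings. There are smooth, compactly supported vorticities, arbitrarily close to the dipole in $L^1\cap L^\infty$, whose evolution reaches a fixed $L^2$ distance from the whole five-parameter family of Lamb-Chaplygin dipoles. A small net circulation sends the dipole around a large circle, on which it repeatedly passes a weak pair of co-rotating vortices. We show that the encounters can be timed so that the pair gives the dipole an amount of energy that does not depend on the size of the perturbation.

\section{Introduction}
The vorticity of an ideal fluid filling the plane obeys the Euler equation
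\begin{equation}\label{euler}
\partial_t\omega+\{\omega,G\omega\}=0,\qquad G\omega:=-\tfrac1{2\pi}\log|\cdot|*\omega,\qquad \{F,H\}:=\partial_1F\,\partial_2H-\partial_2F\,\partial_1H .
\end{equation}
Data in $C_c^\infty(\R^2)$ generate unique global smooth solutions. These conserve the energy $E[\omega]:=\frac12\int\omega\,G\omega$ and the moments $\int\omega$, $\int x\omega$, $\int|x|^2\omega$.

A vorticity travels with velocity $(c,0)$ when $\{\omega,G\omega-cx_2\}=0$. The best known example is the Lamb-Chaplygin dipole. In polar coordinates $(r,\varphi)$, it reads
\begin{equation}\label{lamb}
\omega_{eq}=k^2\psi_{eq}\mathbf 1_\D,\qquad
\psi_{eq}:=G\omega_{eq}-x_2=\begin{cases}\frac{2}{k|J_0(k)|}J_1(kr)\sin\varphi,& r\le1,\\ (r^{-1}-r)\sin\varphi,& r>1,\end{cases}
\end{equation}
where $\D$ is the unit disk, $J_n$ are the Bessel functions and $k=3.83\dots$ is the first positive zero of $J_1$. Its speed is $1$ and its impulse $\int x_2\omega_{eq}$ is $2\pi$. The symmetries of \eqref{euler} generate from it the five-parameter family
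\[
\mathcal M:=\big\{x\mapsto b_1\,\omega_{eq}(b_2Rx+x_0)\ :\ b_1\in\R,\ b_2>0,\ R\in SO(2),\ x_0\in\R^2\big\}.
\]

The variational stability theory of traveling pairs, which goes back to \cite{BLL}, treats vorticities that are odd in $x_2$ and nonnegative in the upper half-plane. In this class the orbital stability of $\omega_{eq}$ is due to Abe and Choi \cite{AC}; see also \cite{ACJ,LSZ}. Abe, Choi, Jeong and Qin \cite{ACJQ} recently removed the sign condition, for localized perturbations that are still odd. Without symmetry, Wang \cite{Wang} proved orbital stability for the truncated dipole in a disk. In the plane, Li, Song and Zhou \cite{LSZ} proved spectral stability, and Numero and Ventura \cite{NV} showed that the linearized flow grows at most quadratically. They traced the growing modes to motions along $\mathcal M$, which suggests that nonlinear solutions might stay close to $\mathcal M$.

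Nonlinear orbital stability without symmetry is recorded as an open problem in \cite{LSZ,ACJQ}. In \cite{NV} the stability question is posed for perturbations that are small in $L^1\cap L^s$, $s>2$, with the distance at later times measured in $L^2$. Our first result answers it in the negative.

\begin{thm}\label{main}
There is $\delta_0>0$ with the following property. For every $\varepsilon>0$ and $s\in(2,\infty)$ there are $\omega_0\in C_c^\infty(\R^2)$ and $t_*>0$ such that
\[
\|\omega_0-\omega_{eq}\|_{L^1\cap L^\infty}+\|\nabla(\omega_0-\omega_{eq})\|_{L^1\cap L^s}<\varepsilon,
\]
while the solution of \eqref{euler} with datum $\omega_0$ satisfies
\[
\inf_{\omega'\in\mathcal M}\|\omega(t_*)-\omega'\|_{L^2}\ge\delta_0 .
\]
\end{thm}

The solution leaves $\mathcal M$ along a curve of traveling waves that are rearrangements of one another. We now describe the curves that can be followed in this way.

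A \emph{profile} is a nonzero, nonincreasing $f\in C_c^\infty([0,\infty))$ that is constant near $0$. Choose $0<a_-<a_+$ with $\supp f'\subset(a_-,a_+)$, and let $\A:=[a_-,a_+]\times\R/\Z$, with coordinates $(a,\theta)$. A \emph{chart} is a smooth embedding $\Phi:\A\to\R^2$ with Jacobian $1$ such that the curve $\Phi(a,\cdot)$ encloses the area $a$. The \emph{core} $f_\Phi\in C_c^\infty(\R^2)$ equals $f(a)$ on this curve and is locally constant outside $\Phi(\A)$.

A \emph{regular branch} is a family $\omega^p(x)=f_{\Phi^p}(x_1,x_2)-f_{\Phi^p}(x_1,-x_2)$, indexed by an open interval $\mathcal P\subset(0,\infty)$, where $f$ is fixed and the charts $\Phi^p:\A\to\{x_2>0\}$ depend smoothly on $p$, subject to two conditions.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} One has $\int x_2\omega^p=p$. For a smooth speed $c(p)>0$, the function $(G\omega^p-c(p)x_2)\circ\Phi^p=:g^p(a)$ is independent of $\theta$, and $\partial_ag^p<0$.
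\item\label{B2} Let $W:=f'/\partial_ag^p$ on $\Phi^p(\A)$ and on its mirror image, and $W:=0$ elsewhere. If $w\in\sqrt W L^2$ has zero $\theta$-average on every streamline of these two annuli and $\int xw=0$, then $\int w^2/W\ge\int w\,Gw$. Equality holds only if $w\in\spn\{\partial_1\omega^p,\partial_2\omega^p\}$.
\end{enumerate}
Condition \ref{B2} says that, to second order, $\omega^p$ is a nondegenerate maximizer of the energy among its rearrangements with the same impulse. Our second result is that such a branch can be traversed.

\begin{thm}\label{drift}
Let $(\omega^p)_{p\in\mathcal P}$ be a regular branch and let $p_0<p_1$ belong to $\mathcal P$. For every $\varepsilon>0$ and $n\in\mathbb N$ there are a solution $\omega$ of \eqref{euler} with $\omega(0)\in C_c^\infty(\R^2)$, a time $t_*>0$ and a rigid motion $R$ such that
\[
\|\omega(0)-\omega^{p_0}\|_{W^{n,1}\cap W^{n,\infty}}<\varepsilon,\qquad \|\omega(t_*)\circ R-\omega^{p_1}\|_{L^1\cap L^\infty}<\varepsilon .
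\]
\end{thm}

Some comments on the two theorems are in order.
\begin{enumerate}[leftmargin=0pt,labelsep=0.5em,itemindent=2em]
\item The energy comes from a \emph{binary}: two vortices of small circulation $\gamma$ that orbit each other at a distance $d$. Their interaction energy is $-\frac{\gamma^2}{2\pi}\log d$, so they release an energy of order one if $d$ grows by a factor $e^{C/\gamma^2}$. We fix $\gamma$, start from a very large $d=L$, and give the dipole the net circulation $L^{-7}$. A dipole with net circulation moves on a circle, as Chaplygin knew (see \cite{MvH} and \cite[Section 2]{NV}). Ours passes the binary once per turn, at a distance of order $L^2$, and about $L^4$ well-timed encounters produce the drift.
\item Both the net circulation and the binary break the odd symmetry, so there is no conflict with \cite{AC,ACJ,ACJQ,LSZ}. The mechanism uses no unstable eigenvalue, in agreement with \cite{LSZ,NV}.
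\item The binary lies far from the dipole, and our perturbations are not small in $L^1(|x|\,dx)$ or in $\dot H^{-1}$. We do not decide stability under such additional smallness assumptions, and we give no effective bound on $t_*$.
\end{enumerate}

The proof is organized as follows. In Section \ref{sec:branch} we construct regular branches that start arbitrarily close to $\omega_{eq}$ and have length bounded below. We rely on the diagonalization of the energy form in \cite{NV}. The main point is that the region of closed streamlines grows with the impulse, so that the vorticity stays away from the separatrices. Smooth dipoles near $\omega_{eq}$ were also constructed in \cite{CZ}, and a different, variational family issuing from $\omega_{eq}$ is studied in \cite{AJQZ}. Steady flows with a prescribed distribution function were constructed near nondegenerate ones in \cite{CS}.

In Section \ref{sec:dynamics} we first build an eight-dimensional manifold of dipole--binary configurations that is invariant to any prescribed order. Related expansions appear in \cite{VW} for slowly deforming domains and in \cite{DG} for viscous dipoles. We then prove that Euler solutions stay near this manifold up to time $L^{12}$. The estimate behind this separates positive from negative frequencies, as in linear adiabatic theory with a spectral gap \cite{Nenciu}; we implement it with the Hilbert transform in time. Finally, we select the phases of the encounters by a nested-interval argument, in the spirit of the anti-integrable limit \cite{AA} and of energy growth by shadowing \cite{GT}.

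\section{Regular branches near the Lamb-Chaplygin dipole}\label{sec:branch}
Let $\mathrm B$ be the closed disk of radius $2$. We call a function \emph{symmetric} if it is even in $x_1$ and odd in $x_2$; its angular modes are then $\sin n\varphi$ with $n$ odd. We denote by $Y^n$ the space of symmetric functions in $C^n(\mathrm B)$. This section proves the following statement.

\begin{prop}\label{branch}
There is $p_1>2\pi$ such that, for every small $\epsilon>0$, there is a regular branch $(\omega^p_\epsilon)$ whose interval contains $[p_\epsilon,p_1]$, where $p_\epsilon\to2\pi$ as $\epsilon\to0$. The functions $\omega_\epsilon^p$ are supported in $\mathrm B$ and bounded in $W^{1,4}$ uniformly in $\epsilon$ and $p$. Moreover, $\omega_\epsilon^{p_\epsilon}\to\omega_{eq}$ in $W^{1,s}$ for every $s<\infty$.
\end{prop}

\subsection{The energy form}
On the space $L^2_0(\D)$ of functions with zero mean, extended by zero outside $\D$, set
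\[
\fq(w,\tilde w):=k^{-2}\la w,\tilde w\ra-\la Gw,\tilde w\ra,\qquad \fq(w):=\fq(w,w).
\]
We use the following result of separation of variables \cite[Sections 3.2--3.3]{NV}. The functions $J_n(jr)\cos n\varphi$ ($n\ge0$) and $J_n(jr)\sin n\varphi$ ($n\ge1$), with $j$ a positive zero of $J_{n-1}$, form an orthogonal basis of $L_0^2(\D)$. In this basis $\fq$ is diagonal, with eigenvalues $k^{-2}-j^{-2}$. Exactly two of them are negative, and the null space is
\[
\mathrm K=\spn\{J_0(kr),J_2(kr)\cos2\varphi,J_2(kr)\sin2\varphi\}=\spn\{J_0(kr),\partial_1\omega_{eq},\partial_2\omega_{eq}\}.
\]

Let $\Pi$ be the orthogonal projection of $L^2(\D)$ onto functions of $\psi_{eq}$, that is, the time average along streamlines, and let $\cZ:=\ker\Pi$. The only critical point of $\psi_{eq}$ in the open upper half-disk is the nondegenerate maximum $x_\circ=(0,z_\circ/k)$, where $J_1'(z_\circ)=0$. An element of $\cZ$ that is continuous at $x_\circ$ vanishes there.

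\begin{lem}\label{form}
\begin{enumerate}[label=\rm(\roman*)]
\item If $w\in\cZ$ and $\int xw=0$, then $\fq(w)\ge0$, with equality only on $\spn\{\partial_1\omega_{eq},\partial_2\omega_{eq}\}$.
\item If $w\in\cZ$ is symmetric and nonzero, then $\fq(w)>0$.
\item If $\phi\in Y^1$ solves $\phi=Gw+x_2$ with $w=k^2\mathbf 1_\D(1-\Pi)\phi$, then $\la x_2,w\ra>0$ and $\oint_{\partial\D}\phi/x_2>0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) This part is essentially contained in \cite[Section 3.3]{NV}. By \eqref{lamb}, $\fq(\omega_{eq},w)=-\la x_2,w\ra$ and $\fq(\partial_\varphi\omega_{eq},w)=-\la x_1,w\ra$. So $\fq$ is negative definite on $\spn\{\omega_{eq},\partial_\varphi\omega_{eq}\}$. Counting negative directions, we obtain on the $\fq$-orthogonal complement
\begin{equation}\label{nonneg}
\fq(w)\ge0\quad\text{if }w\in L^2_0(\D)\text{ and }\textstyle\int xw=0,\qquad\text{with equality only if }w\in\mathrm K .
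\end{equation}
Finally, $\partial_j\omega_{eq}\in\cZ$, while $J_0(kr)\notin\cZ$ because $J_0(z_\circ)=J_1(z_\circ)/z_\circ\ne0$.

(ii) Let $w_\circ:=x\cdot\nabla\omega_{eq}+\omega_{eq}$. Scaling gives $Gw_\circ=x\cdot\nabla\psi_{eq}-\psi_{eq}$, so that $\fq(w_\circ,\cdot)=2\la\psi_{eq},\cdot\ra$. Integration by parts gives $\fq(w_\circ)=0$ and $\la x_2,w_\circ\ra=-4\pi$. We may therefore write $w=tw_\circ+w_1+w_3$, where $w_1$ has only the mode $n=1$ and satisfies $\int xw_1=0$, and $w_3$ has only modes $n\ge3$. We have $\la\psi_{eq},w\ra=0$ and $k<4$, and the positive zeros of $J_{n-1}$ exceed $5$ for $n\ge3$. Hence
\begin{equation}\label{gap}
\fq(w)=\fq(w_1)+\fq(w_3)\ge\fq(w_1)+\tfrac1{50}\|w_3\|_{L^2}^2 .
\end{equation}
By \eqref{nonneg}, this is positive unless $w=tw_\circ$. In that case $t=0$, because $w_\circ(x_\circ)\ne0$.

(iii) Here $w\ne0$, since $x_2$ is not a function of $\psi_{eq}$. Testing the equation with $w$ gives $\la x_2,w\ra=\fq(w)>0$. On $\partial\D$ we have $Gw=\sum_{n\text{ odd}}\frac1{2\pi n}\la r^n\sin n\varphi,w\ra\sin n\varphi$, with convergence in $H^{3/2}$. For odd $n$, the function $\sin n\varphi/\sin\varphi$ has mean $1$ and $L^2$ norm $O(\sqrt n)$. We can thus divide and integrate term by term:
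\[
\frac1{2\pi}\oint_{\partial\D}\frac{\phi}{x_2}=1+\frac{\fq(w)+\la H,w_3\ra}{2\pi},\qquad H:=\sum_{n\ge3\text{ odd}}\frac{r^n\sin n\varphi}{n}.
\]
Now $\|H\|_{L^2(\D)}^2=\sum\frac{\pi}{n^2(2n+2)}\le\frac\pi8\big(\frac{\pi^2}8-1\big)<\frac\pi{32}$. By \eqref{gap}, the right-hand side above is at least $1-\frac1{2\pi}\cdot\frac{50}4\cdot\frac\pi{32}>0$.
\end{proof}

\subsection{A smooth starting point}
Let $\psi\in Y^2$ be close to $\psi_{eq}$. Then $\rho:=\psi/x_2$ is $C^1$-close to $\psi_{eq}/x_2$, which vanishes exactly on $\partial\D$, with radial derivative $-2$. So $\D_\psi:=\{x\in\mathrm B:x_2>0,\ \psi>0\}$ is a small $C^1$ deformation of the upper half-disk. Near $(\pm1,0)$ the pair $(x_2,\rho)$ is a $C^1$ coordinate system, in which $\psi=x_2\rho$. It follows that the only critical point of $\psi$ in $\D_\psi$ is a nondegenerate maximum near $x_\circ$, and that the other level sets in $\D_\psi$ are Jordan curves. Put
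\[
\mathsf A_\psi(s):=|\{x\in\D_\psi:\psi>s\}|,\qquad \tau_\psi(s):=-\mathsf A_\psi'(s)=\oint_{\D_\psi\cap\{\psi=s\}}\frac{dl}{|\nabla\psi|}.
\]
The descriptions near the maximum and the two corners give, uniformly in $\psi$,
\begin{equation}\label{period}
C^{-1}\le\tau_\psi(s)\le C\log(2+1/s),\qquad \int_{\D_\psi}\tau_\psi(\psi)^n\,dx=\int\tau_\psi^{n+1}\,ds\le C_n .
\end{equation}
The area $|\D_\psi|$ is a $C^1$ function of $\psi\in Y^2$. Its derivative in the direction $\phi$ is
\begin{equation}\label{area}
\frac12\oint_{\{\rho=0\}}\frac{\phi}{x_2}\,\frac{dl}{|\nabla\rho|}.
\end{equation}

Let $s_\circ:=\psi_{eq}(x_\circ)$. Choose a smooth $F_\epsilon$ with $0\le F'_\epsilon\le k^2$ and
\[
F_\epsilon=0\text{ on }(-\infty,\epsilon^2],\qquad F_\epsilon'=k^2\text{ on }[2\epsilon^2,s_\circ-2\epsilon],\qquad F_\epsilon'=0\text{ on }[s_\circ-\epsilon,\infty).
\]
Write $F_\epsilon[\psi]$ for the odd extension of $F_\epsilon(\psi)\mathbf 1_{\mathrm B\cap\{x_2>0\}}$. We solve $\psi=GF_\epsilon[\psi]-x_2$ in $Y^0$.

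The map $G:L^2(\mathrm B)\to C(\mathrm B)$ is compact, and $\mathrm K$ has no nonzero symmetric element. So $1-k^2G\mathbf 1_\D$ is invertible on $Y^0$. We have $\|F_\epsilon[\psi_{eq}]-\omega_{eq}\|_{L^2}=O(\epsilon^{3/2})$, since the upper truncation acts on a set of area $O(\epsilon)$. Also $F'_\epsilon(\psi)\to k^2\mathbf 1_\D$ in $L^2(\mathrm B\cap\{x_2>0\})$, uniformly for $\|\psi-\psi_{eq}\|_{\infty}\le\epsilon$. The contraction principle gives a solution with $\|\psi_\epsilon-\psi_{eq}\|_\infty=O(\epsilon^{3/2})$.

Then $\omega_\epsilon:=F_\epsilon[\psi_\epsilon]\to\omega_{eq}$ uniformly, so $\psi_\epsilon\to\psi_{eq}$ in $C^1$. By the chain rule $\omega_\epsilon\to\omega_{eq}$ in every $W^{1,s}$, $s<\infty$, and so $\psi_\epsilon\to\psi_{eq}$ in $C^2$. By elliptic regularity $\psi_\epsilon$ is smooth. Its maximum on $\D_{\psi_\epsilon}$ exceeds $s_\circ-\epsilon$. Therefore $f_\epsilon:=F_\epsilon\circ\mathsf A_{\psi_\epsilon}^{-1}$, extended by zero, is a profile, and $\supp f_\epsilon\subset[0,|\D_{\psi_\epsilon}|)$. By \eqref{period}, $|f_\epsilon'|\le C$. Moreover $f_\epsilon'\to-k^2/(\tau_{\psi_{eq}}\circ\mathsf A_{\psi_{eq}}^{-1})$ locally uniformly on $(0,\pi/2)$.

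\subsection{Continuation with a fixed profile}
Call a pair $(\epsilon,\psi)$, with $\psi\in Y^2$, \emph{$\eta$-close} if
\begin{equation}\label{close}
\epsilon<\eta,\qquad\|\psi-\psi_{eq}\|_{C^2}<\eta,\qquad\supp f_\epsilon\subset[0,|\D_\psi|).
\end{equation}
For such a pair let $\cN(\psi)$ be the odd extension of $f_\epsilon(\mathsf A_\psi(\psi))\mathbf 1_{\D_\psi}$. The support of $f_\epsilon'$ corresponds to a compact family of regular level curves. Applying the implicit function theorem to these curves, we see that $(\psi,x)\mapsto\cN(\psi)(x)$ is of class $C^n$ on its domain in $Y^n\times\mathrm B$, for $n\ge2$. So $\cN$ is of class $C^l$ from $Y^{n}$ to $Y^{n-l}$. In particular $G\cN$ is of class $C^1$ from $Y^n$ to $Y^n$, with compact derivative. The coarea formula gives
\[
\cN'(\psi)\phi=W(1-\Pi_\psi)\phi,\qquad\nabla[\cN(\psi)]=W\nabla\psi .
\]
Here $W$ is the even extension of $|f_\epsilon'(\mathsf A_\psi(\psi))|\,\tau_\psi(\psi)\mathbf 1_{\D_\psi}$, and $\Pi_\psi$ is the time average along the level curves in $\D_\psi$ and in its mirror image.

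\begin{lem}\label{uniform}
There are $\eta,C>0$ such that the following holds for every $\eta$-close pair.
\begin{enumerate}[label=\rm(\roman*)]
\item The operator $1-G\cN'(\psi)$ is invertible on $Y^1$. The function $\phi:=(1-G\cN'(\psi))^{-1}x_2$ satisfies $\|\phi\|_{C^1}\le C$ and $\int x_2\,\cN'(\psi)\phi\ge1/C$, and it makes \eqref{area} positive.
\item If $0\ne w\in\sqrt WL^2$ satisfies $\Pi_\psi w=0$, $\int xw=0$ and $\int w\nabla\omega_{eq}=0$, then $\int w^2/W>\int w\,Gw$.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to consider sequences of $\eta_n$-close pairs with $\eta_n\to0$, and we pass to subsequences freely. We have $W_n\to k^2\mathbf 1_\D$ almost everywhere, hence in every $L^s$, $s<\infty$, by \eqref{period}. If $\phi_n\to\phi$ in $C(\mathrm B)$, then $\Pi_{\psi_n}\phi_n\to\Pi\phi$ boundedly and almost everywhere in $\D$. Thus $\cN'(\psi_n)\phi_n\to k^2\mathbf 1_\D(1-\Pi)\phi$ in $L^4$.

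(i) Suppose that $\phi_n-G\cN'(\psi_n)\phi_n=t_nx_2$, with $\phi_n$ bounded in $Y^1$ and $t_n\to t$. As $G:L^4(\mathrm B)\to C^1(\mathrm B)$ is compact, $\phi_n\to\phi$ in $Y^1$, where $\phi=Gw+tx_2$ and $w=k^2\mathbf 1_\D(1-\Pi)\phi$. If $t=0$, then $\fq(w)=0$, and $\phi=0$ by Lemma \ref{form}(ii). With the Fredholm alternative, this proves invertibility and the $C^1$ bound. Taking $t_n=1$, we obtain the two remaining claims from Lemma \ref{form}(iii).

(ii) Otherwise there are such functions $w_n=\sqrt{W_n}u_n$ with $\|u_n\|_{L^2}=1\le\int w_nGw_n$. Let $u_n\rightharpoonup u$ in $L^2$. Then $w_n\rightharpoonup w:=k\mathbf 1_\D u$ in $L^{3/2}$, and $Gw_n\to Gw$ uniformly on $\mathrm B$. Hence $\int wGw\ge1\ge k^{-2}\|w\|_{L^2}^2$, so $w\ne0$ and $\fq(w)\le0$. All the constraints pass to the limit; the first one says that $\int w_nF(\psi_n)=0$ for every continuous $F$. This contradicts Lemma \ref{form}(i).
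\end{proof}

\begin{proof}[Proof of Proposition \ref{branch}]
Consider the equation $\psi=G\cN(\psi)-cx_2$. It is solved by $\psi_\epsilon$ for $c=1$, and its $\eta$-close solutions are smooth by elliptic regularity. By Lemma \ref{uniform}(i) and the Fredholm alternative, the implicit function theorem applies in every $Y^n$, $n\ge2$. It gives a curve of solutions $\psi^c$ with $-\partial_c\psi^c=\phi$, of class $C^1$ in every $Y^n$. Repeated differentiation of the equation shows that the curve is smooth.

We follow it for decreasing $c$, as long as \eqref{close} holds. By Lemma \ref{uniform}(i) the area $|\D_{\psi^c}|$ increases, so the last condition in \eqref{close} cannot fail. The same lemma gives $\|\psi^c-\psi_\epsilon\|_{C^1}\le C(1-c)$. By \eqref{period}, $\cN(\psi^c)$ is bounded in $W^{1,4}$, so $\psi^c$ is bounded in $C^{2,1/2}$, uniformly in $\epsilon$. By interpolation there is $c_0\in(0,\frac12)$, independent of $\epsilon$, such that $\|\psi^c-\psi_{eq}\|_{C^2}\le\eta/2$ if $1-c\le c_0$ and $\epsilon$ is small. These bounds also give a limit in $Y^2$ at any endpoint. So the curve exists on a neighborhood of $[1-c_0,1]$.

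The impulse $p(c):=\int x_2\cN(\psi^c)$ satisfies $-p'(c)\ge1/C$, and $p_\epsilon:=p(1)\to2\pi$. We use $p$ as the parameter and set $p_1:=2\pi+c_0/(2C)$. The charts are the action-angle coordinates of $\psi^c$: $a$ is the enclosed area, and $\theta$ is the travel time from the upper intersection with the $x_2$-axis, divided by the period. This gives \ref{B1}.

For \ref{B2}, let $\omega=\cN(\psi^c)$. The functions $\partial_j\omega=W\partial_j\psi^c$ have zero streamline averages and zero first moments. They lie in the radical of the form $\int w^2/W-\int wGw$, because $G\partial_j\omega-\partial_j\psi^c$ is constant. By Lemma \ref{uniform}(ii), the matrix $\la\partial_j\omega,\partial_l\omega_{eq}\ra$ is then invertible. So every $w$ as in \ref{B2} satisfies the constraints of that lemma after we subtract a combination of $\partial_1\omega$ and $\partial_2\omega$. This proves \ref{B2}.
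\end{proof}

\section{Nonlinear dynamics near a regular branch}\label{sec:dynamics}
Fix a regular branch, numbers $p_-<p_0<p_1$ in $\mathcal P$, and a compact interval $\mathcal P'\subset\mathcal P$ containing $[p_-,p_1]$ in its interior. Fix also $\gamma>0$ so small that
\begin{equation}\label{gamma}
\frac{\gamma^2}{4\pi c(p)}\Big|\frac{d}{dp}\log\frac{p}{c(p)}\Big|\le\frac12\qquad\text{on }\mathcal P' .
\end{equation}
Constants may depend on all these choices, but not on the large parameter $L$ used below. We identify $\R^2$ with $\C$.

\subsection{The slow manifold}\label{sec:slow}
There are four cores. The indices $i=\pm$ refer to the dipole and $i=1,2$ to the binary. For small $\mu$, let
\[
f_+:=\Big(1+\frac{\mu}{\int f}\Big)f,\qquad f_-:=-f,\qquad f_1=f_2:=\frac{\gamma}{\int f}\,f,
\]
and let $\sg_i$ be the sign of $f_i$. The dipole has circulation $\mu$, and each core of the binary has circulation $\gamma$. Set $\Phi^p_+:=\Phi^p$, $\Phi^p_-(a,\theta):=\overline{\Phi^p(a,-\theta)}$ and $\Phi^\circ(a,\theta):=\sqrt{a/\pi}\,e^{2\pi\im\theta}$. The slow variables and the small parameters are
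\[
X=(z_0,\alpha,p,z_1,z_2)\in\C\times\R\times\mathcal P'\times\C^2\subset\R^8,\qquad\lambda=(\mu,q_{01},q_{02},q_{12}),\qquad q_{jl}:=\frac1{z_j-z_l}.
\]
A \emph{symbol} is a smooth function of $(p,\alpha,\lambda)$, and possibly of $(a,\theta)$, that is $2\pi$-periodic in $\alpha$ and defined for all small $\lambda\in\R\times\C^3$. The derivatives $\partial_{X_j}$ act on symbols through $dq_{jl}=-q_{jl}^2\,d(z_j-z_l)$. They do not lower the order of vanishing at $\lambda=0$.

Given real symbols $\chi_i=O(|\lambda|)$, define
\[
\Phi_\pm:=z_0+e^{\im\alpha}\,\Phi^p_\pm\circ\exp\chi_\pm,\qquad\Phi_i:=z_i+\Phi^\circ\circ\exp\chi_i\quad(i=1,2),\qquad\omega_X:=\sum_i(f_i)_{\Phi_i}.
\]
Here $\exp\chi$ is the time-one map of the vector field $\{\cdot,\chi\}$, the bracket being taken in $(a,\theta)$. To accommodate these maps we shrink $\A$ slightly, finitely many times, keeping $\supp f'$ in its interior.

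From now on $f$, $\Phi$, $\chi$, $\sg$ and similar objects are quadruples indexed by $i$. Products are taken componentwise, $\int_\A$ includes the sum over $i$, and $\Phi_*h:=\sum_ih_i\circ\Phi_i^{-1}$, each term being extended by zero. We denote by $Q$ the operator that removes the $\theta$-average.

Since charts preserve enclosed areas, their variations are Hamiltonian. That is, there are symbols $\xi_1,\dots,\xi_8$ such that $\partial_{X_j}(F\circ\Phi)=\{F\circ\Phi,\xi_j\}$ for every fixed function $F$ on the plane. We normalize each component to have zero mean. The identity $(f_i)_{\Phi_i}\circ\Phi_i=f_i$ and the equality of mixed derivatives give
\begin{equation}\label{generators}
\partial_{X_j}\omega_X=-\Phi_*(f'\partial_\theta\xi_j),\qquad\partial_{X_j}\xi_l-\partial_{X_l}\xi_j=\{\xi_l,\xi_j\}+\text{const}.
\end{equation}

We look for a slow equation $\dot X=V$, where $V$ is a symbol. At $\lambda=0$ we prescribe $\dot z_0=c(p)e^{\im\alpha}$, with all other components zero. Then
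\begin{equation}\label{raises}
V\cdot\partial_X\ \text{ raises the order of vanishing of a symbol at $\lambda=0$ by at least one.}
\end{equation}
Define $g$, $\cR$ and $\nu$ by
\begin{equation}\label{invariance}
(G\omega_X)\circ\Phi=V\cdot\xi+g(a)+\cR,\qquad Q\cR=\cR,\qquad\nu:=-\partial_ag .
\end{equation}
Both $\cR$ and $\nu$ are symbols, because $\log|z_j-z_l+z|=\log|z_j-z_l|+\log|1+q_{jl}z|$. At $\lambda=0$ the dipole and the two radial cores decouple, $\cR=0$, and $\sg\nu>0$. If $\cR$ vanished identically, $\omega_{X(t)}$ would solve \eqref{euler} whenever $\dot X=V$.

Let $\sH$ be the real Hilbert space of quadruples $h=Qh$ with scalar product $\la h,\tilde h\ra:=\int_\A|f'|h\tilde h$. Set
\[
\cK h:=Q\big[(G\Phi_*(f'h))\circ\Phi\big],\qquad A:=\sg(\nu+\cK),\qquad b_j:=\sg Q\xi_j,\qquad\varpi_{jl}:=\int_\A\xi_j\,f'\,\partial_\theta\xi_l .
\]
The operator $\cK$ gains two derivatives. It depends smoothly on $(p,\alpha,\lambda)$, both on $\sH$ and on Sobolev spaces. The operator $A$ is self-adjoint, and
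\begin{equation}\label{Aform}
\la Ah,h\ra=\int_\A|f'||\nu|h^2-\int w\,Gw,\qquad w=\Phi_*(f'h).
\end{equation}

\begin{lem}\label{coercive}
At $\lambda=0$ the matrix $\varpi$ is invertible, and $A$ is coercive on $N:=\{b_1,\dots,b_8\}^\perp$.
\end{lem}
\begin{proof}
We may take $z_0=0$ and $\alpha=0$. The translations are generated by $x_2$ and $-x_1$. By \eqref{generators}, the corresponding rows of $\varpi$ are, up to sign, the derivatives of the first moments. For a radial core this gives a block of determinant $\gamma^2$. The first moment of the dipole is $\im pe^{\im\alpha}$. It does not depend on $z_0$ and is a local diffeomorphism in $(\alpha,p)$. As $\varpi$ is antisymmetric, the dipole block is invertible as well.

For a radial core, $\nu_i=\frac1{4\pi a}\int_0^af_i$. On the mode $e^{2\pi\im n\theta}$, the operator $-\cK$ has the kernel
\[
k_n(a,\tilde a):=\frac1{4\pi|n|}\Big(\frac{\min(a,\tilde a)}{\max(a,\tilde a)}\Big)^{|n|/2}
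\]
with respect to $|f_i'(\tilde a)|\,d\tilde a$. Integration by parts gives $\int k_1(a,\tilde a)\sqrt{\tilde a}\,|f_i'(\tilde a)|\,d\tilde a=\nu_i(a)\sqrt a$. On the modes $|n|=1$ the form \eqref{Aform} therefore equals
\[
\frac12\iint k_1(a,\tilde a)\sqrt{a\tilde a}\,\Big|\frac{h(a)}{\sqrt a}-\frac{h(\tilde a)}{\sqrt{\tilde a}}\Big|^2|f_i'(a)f_i'(\tilde a)|\,da\,d\tilde a,
\]
which vanishes only on translations. On the other modes it is positive, since $0<k_n\le k_1/2$.

Together with \ref{B2}, this shows that $\la Ah,h\ra\ge0$ on $N$, with equality only if $h=\partial_\theta(v\cdot\xi)$ for some $v\in\R^8$. Such an $h$ lies in $N$ only if $\varpi v=0$. So the form is positive on $N$. It is coercive because $|\nu|$ is bounded below and $\cK$ is compact.
\end{proof}

\begin{lem}\label{slow}
For every $K\ge2$ one can choose $\chi$ and $V$ so that $\cR=O(|\lambda|^K)$. Moreover, up to errors $O(|\mu|+|q_{01}|+|q_{02}|)$, the following holds.
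\begin{enumerate}[label=\rm(\roman*)]
\item $\chi_\pm=0$, and the $z_0$-component of $V$ is $c(p)e^{\im\alpha}$.
\item $\chi_1$, $\chi_2$ and the components $V_{z_1}$, $V_{z_2}$ depend on the parameters only through $q_{12}$, equivariantly under rotations, and $V_{z_1}-V_{z_2}=\frac{\im\gamma}\pi\overline{q_{12}}+O(|q_{12}|^2)$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\cR=\cR^{(n)}+O(|\lambda|^{n+1})$, with $\cR^{(n)}$ a homogeneous polynomial of degree $n\ge1$ in the real components of $\lambda$. Add to $\chi$ and $V$ homogeneous terms $\chi^{(n)}=Q\chi^{(n)}$ and $v$ of the same degree, and put $h:=-\partial_\theta\chi^{(n)}$. By \eqref{raises}, the derivative of $\chi^{(n)}$ along $V$ has order $n+1$. So $\cR$ changes by $(\nu+\cK)h-Q(v\cdot\xi)+O(|\lambda|^{n+1})$, with $\nu$, $\cK$ and $\xi$ taken at $\lambda=0$. It suffices to solve
\begin{equation}\label{homological}
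(\nu+\cK)h-Q(v\cdot\xi)=-\cR^{(n)},\qquad\la b_j,h\ra=0\quad(j=1,\dots,8).
\end{equation}
For every $s\ge0$, this is a Fredholm system of index zero on $QH^s(\A)^4\times\R^8$. A solution of the homogeneous system has $\la Ah,h\ra=0$, so $f'h=0$ by Lemma \ref{coercive}. Then $\nu h=Q(v\cdot\xi)$, which gives $\varpi v=0$, and so $v=0$ and $h=0$. Thus \eqref{homological} has a unique solution, smooth in all variables. We iterate for $n=1,\dots,K-1$.

The set $\{q_{01}=q_{02}=0\}$ is invariant under the vector fields $\partial_{X_j}$. On it the dipole and the binary do not interact, and \eqref{homological} is always block diagonal. By induction, on this set the terms of the dipole depend only on $(p,\alpha,\mu)$ and those of the binary only on $q_{12}$. The latter are equivariant by uniqueness. For $n=1$, each core of the binary sees the uniform point-vortex velocity $\pm\frac{\im\gamma}{2\pi}\overline{q_{12}}$ of the other one. So $h=0$, and $v$ is that velocity.
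\end{proof}

We record the linearized form of the invariance. Apply $\partial_{X_j}$ to \eqref{invariance}. The left-hand side gives $(G\partial_{X_j}\omega_X)\circ\Phi+\{V\cdot\xi+g+\cR,\xi_j\}$. Using \eqref{generators}, we find
\begin{equation}\label{tangent}
S_j:=V\cdot\partial_X\xi_j+\nu\partial_\theta\xi_j+\big(G\Phi_*(f'\partial_\theta\xi_j)\big)\circ\Phi=-(\partial_{X_j}V)\cdot\xi+\tilde g_j(a)+O(|\lambda|^K),
\end{equation}
where the functions $\tilde g_j$ are bounded and independent of $\theta$.

\subsection{An adiabatic estimate}
The linearized flow transverse to the slow manifold has a positive Hamiltonian that varies at the rate $O(L^{-1})$. An energy estimate would therefore allow exponential growth long before time $L^{12}$. The next lemma excludes it.

\begin{lem}\label{adiabatic}
Given $C_0\ge1$ and an integer $n\ge1$, there are $\kappa_0,C>0$ such that the following holds for $0<\kappa\le\kappa_0$ and $\kappa^{-1}\le\Lambda\le\kappa^{-n}$. Let $J$ be a skew-adjoint operator on a real Hilbert space, with $\|J\|\le\Lambda$ and $\|J^{-1}\|\le1$. Let $B(t)$, $t\in\R$, be self-adjoint operators with $C_0^{-1}\le B\le C_0$ and $\int\|\dot B\|\,dt<\infty$, whose Fourier transform in $t$ is supported in $[-\kappa,\kappa]$. If
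\[
B\dot U=JU+F\quad\text{on }[0,T'],\qquad U(0)=0,\qquad T'\le\Lambda,
\]
then $\sup_{[0,T']}|U|\le C\Lambda^3\sup_{[0,T']}|F|$.
\end{lem}
\begin{proof}
Extend $F$ by zero and $U$ as a solution on $\R$. For $t>T'$ we have $\frac d{dt}(B^{-1}JU,JU)=(\partial_t(B^{-1})JU,JU)$, so $U$ is bounded. Put $y:=e^{-t/\Lambda}U$, $z:=\dot y+y/\Lambda$ and $\tilde F:=e^{-t/\Lambda}F$. Then $y\in H^1(\R)$ and
\begin{equation}\label{weighted}
Bz=Jy+\tilde F,\qquad\|z\|\le C_0(\Lambda\|y\|+\|\tilde F\|).
\end{equation}
In this proof, norms $\|\cdot\|$ and brackets $\la\cdot,\cdot\ra$ of functions are those of $L^2(\R)$.

\emph{Low frequencies.} Let $P_r$ be the projection onto time frequencies in $[-r,r]$. Since $y=J^{-1}(Bz-\tilde F)$,
\[
\|P_ry\|\le C_0(r+2\kappa)\|P_{r+\kappa}y\|+\|\tilde F\|.
\]
We use this for $r=\kappa,2\kappa,\dots,n\kappa$, and separately for $r=1/(4C_0)$. For small $\kappa$ we obtain
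\begin{equation}\label{low}
\|P_\kappa y\|\le C\kappa^n\|y\|+2\|\tilde F\|,\qquad\|y\|\le C\big\||\partial_t|^{1/2}y\big\|+2\|\tilde F\|.
\end{equation}

\emph{The action is small.} Let $\Hi$ be the Hilbert transform in time, so that $\Hi^*=-\Hi$, $\Hi^2=-1$ and $\Hi\partial_t=|\partial_t|$. The self-adjoint operator $[B,\Hi]$ annihilates functions with no frequencies in $[-\kappa,\kappa]$. Hence
\[
|\la Bz,\Hi z\ra|=\tfrac12\big|\la[B,\Hi]P_\kappa z,P_\kappa z\ra\big|\le C\|P_\kappa y\|^2 .
\]
Pair \eqref{weighted} with $\Hi z=|\partial_t|y+\Hi y/\Lambda$. As $\la Jy,|\partial_t|y\ra=0$, we get
\begin{equation}\label{action}
|\la Jy,\Hi y\ra|\le C\Lambda\big(\kappa^{2n}\|y\|^2+\|\tilde F\|^2+\Lambda\|\tilde F\|\|y\|\big).
\end{equation}

\emph{The action is coercive.} Let $u:=\Hi y$, so that $\dot y=-|\partial_t|u$. Pairing \eqref{weighted} with $u$ gives
\[
\la|\partial_t|u,Bu\ra\le|\la Jy,\Hi y\ra|+C_0\kappa\|y\|^2+\|\tilde F\|\|y\|.
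\]
Bernstein's inequality gives $\|B(t)-B(s)\|\le2C_0\min(1,\kappa|t-s|)$. By Young's inequality,
\[
\la|\partial_t|u,Bu\ra=\frac1{2\pi}\iint\frac{\big(u(t)-u(s),\,B(t)u(t)-B(s)u(s)\big)}{(t-s)^2}\,dt\,ds\ge\frac1{2C_0}\big\||\partial_t|^{1/2}y\big\|^2-C\kappa\|y\|^2 .
\]
Combining the last two bounds with \eqref{low} and \eqref{action}, and using $\Lambda\kappa^{2n}\le\kappa$, we find
\[
\|y\|^2\le C\big(\kappa\|y\|^2+\Lambda\|\tilde F\|^2+\Lambda^2\|\tilde F\|\|y\|\big).
\]
So $\|y\|\le C\Lambda^2\|\tilde F\|$ and, by \eqref{weighted}, $\|\dot y\|\le C\Lambda^3\|\tilde F\|$. The claim follows from $\sup|y|^2\le2\|y\|\|\dot y\|$ and $\|\tilde F\|\le\Lambda^{1/2}\sup|F|$.
\end{proof}

\subsection{Reduction to the slow manifold}
For large $L$ we set
\[
\mu:=L^{-7},\qquad T:=L^{12},\qquad\Lambda:=T^{22},\qquad\delta:=\Lambda^{-10}.
\]
We apply Lemma \ref{slow} with $K=5280$, so that $L^{-K}=\delta^2$. Let $\mathcal X_L$ be the set of those $X$ for which $p\in[p_-,p_1]$ and $|z_j-z_l|\ge L/2$ for $j\ne l$. On it $|\lambda|\lesssim L^{-1}$.

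\begin{prop}\label{reduction}
Let $L$ be large and let $X_0$ be an interior point of $\mathcal X_L$. Let $\omega=\sum_i\omega_i$ be the solution of \eqref{euler} with datum $\omega_{X_0}$, where $\omega_i$ is the $i$-th core transported by the flow. There is a smooth curve $X(t)$ starting at $X_0$ and depending continuously on $X_0$, with the following property. Until $t=T$ or $X(t)\in\partial\mathcal X_L$, the difference $\omega_i(t)-(f_i)_{\Phi_i}$, with $\Phi=\Phi(X(t))$, is supported in $\Phi_i(\A)$, and
\[
|\dot X-V(X)|+\sum_i\|\omega_i(t)-(f_i)_{\Phi_i}\|_{L^\infty}\le L^{-12}.
\]
\end{prop}
\begin{proof}
\emph{Step 1: the equation in the moving charts.} Let $\tilde w_i:=\omega_i\circ\Phi_i(X)-f_i$. We determine $X(t)$ by
\begin{equation}\label{modulation}
\int_\A\xi_j\tilde w=0,\qquad j=1,\dots,8 .
\end{equation}
The Jacobian of this system with respect to $X$ is $\varpi+O(\|\tilde w\|_{C^1})$. By Lemma \ref{coercive}, the implicit function theorem provides $X(t)$, with the stated dependence on $t$ and $X_0$, as long as $\tilde w$ is small. Put $v:=\dot X-V(X)$ and $w:=\omega-\omega_X$. By \eqref{invariance},
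\begin{equation}\label{chartEuler}
\partial_t\tilde w+\{f+\tilde w,g+\Psi\}=0,\qquad\Psi:=(Gw)\circ\Phi-v\cdot\xi+\cR .
\end{equation}
Take $\varsigma\in C_c^\infty(a_-,a_+)$ equal to $1$ near $\supp f'$. Let $a+h$ be transported by the Hamiltonian $g+\varsigma\Psi$, that is,
\begin{equation}\label{heq}
\partial_th+\nu\partial_\theta h+\partial_\theta(\varsigma\Psi)+\{h,\varsigma\Psi\}=0,\qquad h(0)=0 .
\end{equation}
We assume that $X\in\mathcal X_L$ and $\|h\|_{H^5}\le\delta$ on an interval $[0,T']$ with $T'\le T$, and we shall improve the last bound.

As $h$ is small, $\varsigma=1$ on the support of $\nabla[f(a+h)]$. So $f_i(a+h_i)\circ\Phi_i^{-1}$, extended as a locally constant function, solves the same transport equation as $\omega_i$. The two functions therefore coincide. Thus $w=\Phi_*\tilde w$ and $\tilde w=f(a+h)-f(a)$. Each $\tilde w_i$ has zero integral, so uniformly in $X$
\begin{equation}\label{elliptic}
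\|\Psi\|_{H^{s+2}}\lesssim\|\tilde w\|_{H^s}+|v|+\delta^2,\qquad\|\tilde w\|_{H^s}\lesssim\|h\|_{H^s},\qquad s=0,\dots,5 .
\end{equation}

\emph{Step 2: the modulation error is quadratic.} We differentiate \eqref{modulation}, insert \eqref{chartEuler}, integrate by parts and use the symmetry of $G$. With $S_j$ as in \eqref{tangent}, this gives
\[
(\varpi v)_j=-\int_\A S_j\tilde w+O(\delta|v|+\delta^2).
\]
In particular $v=O(\delta)$, and so $\|\Psi\|_{H^7}\lesssim\delta$. Averaging \eqref{heq} in $\theta$ gives $|h-Qh|\lesssim T\delta^2$, whence $\tilde w=f'Qh+O(T\delta^2)$. By \eqref{tangent} and \eqref{modulation} we now have $\int_\A S_j\tilde w=O(T\delta^2)$. Therefore
\begin{equation}\label{quadratic}
|v|+\|\tilde w-f'Qh\|_{L^\infty}+\sum_j|\la b_j,Qh\ra|\lesssim T\delta^2 .
\end{equation}

\emph{Step 3: derivatives cost powers of $T$.} Order the $21$ derivatives $\partial^\beta=\partial_a^j\partial_\theta^l$ with $j+l\le5$, first by $j+l$ and then by $j$. We apply each of them to \eqref{heq} and estimate in $L^2(\A)$. The transport terms are skew-symmetric. The commutator with $\nu\partial_\theta$ contains only derivatives of $h$ that precede $\partial^\beta$. The commutator with $\{\cdot,\varsigma\Psi\}$ is $O(\delta^2)$. By \eqref{elliptic} and \eqref{quadratic}, the term $\partial^\beta\partial_\theta(\varsigma\Psi)$ is $O(\|h\|_{H^{|\beta|-1}}+T\delta^2)$ if $\beta\ne0$, and $O(\|Qh\|_\sH+T\delta^2)$ if $\beta=0$. Integrating in time $21$ times, we obtain
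\begin{equation}\label{poly}
\sup_{[0,T']}\|h\|_{H^5}\lesssim T^{21}\Big(\sup_{[0,T']}\|Qh\|_\sH+T\delta^2\Big).
\end{equation}

\emph{Step 4: the linear system.} By Lemma \ref{coercive} and continuity, the operator $\tilde A:=A+C_1\sum_j\la b_j,\cdot\ra b_j$ is uniformly coercive on $\sH$ if $C_1$ is large and $\lambda$ is small. Let $J:=-\sg\partial_\theta$. By \eqref{heq} and \eqref{quadratic},
\[
\partial_tQh=J\tilde A\,Qh+O(T\delta^2)\qquad\text{in }\sH .
\]
Let $P$ be the projection onto the modes $e^{2\pi\im n\theta}$ with $0<2\pi|n|\le\Lambda$. Then $\|(1-P)Qh\|_\sH\lesssim\Lambda^{-5}\delta$. On $P\sH$ we have $\|J\|\le\Lambda$ and $\|J^{-1}\|\le1$. With $\mathcal B(X):=(P\tilde AP)^{-1}$, the function $U:=J^{-1}PQh$ satisfies
\begin{equation}\label{Ueq}
\mathcal B(X)\dot U=JU+O(\Lambda^{-5}\delta),\qquad\dot U=O(\delta).
\end{equation}

We replace $\mathcal B(X(t))$ by a function with small Fourier support. Let $\ell:=L^{1/2}$, and extend $X$ to $[-\ell,T'+\ell]$ by solving $\dot X=V$. The extension keeps $p\in\mathcal P'$ and $|\lambda|\lesssim L^{-1}$. Take a cutoff $0\le\Xi\le1$ supported in this interval and equal to $1$ on $[0,T']$, with $|\Xi^{(j)}|\lesssim\ell^{-j}$. Let $B_j(t)$ be the value at $(t,X(t))$ of
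\[
(\partial_t+V\cdot\partial_X)^j\big[\Xi(t)\mathcal B(X)+1-\Xi(t)\big].
\]
By \eqref{raises}, $\|B_j\|\lesssim\ell^{-j}$. Since $|v|\lesssim\delta$, also $\|\dot B_j-B_{j+1}\|\lesssim\delta$. Taylor's formula then gives, for all real $t$ and $s$,
\[
B_0(t-s)=\sum_{j<K}\frac{(-s)^j}{j!}B_j(t)+O\big(\ell^{-K}|s|^K+\delta(1+|s|)^K\big).
\]
Let $\kappa:=L^{-1/4}$, so that $\kappa^K=\Lambda^{-5}$. Let $\rho$ be a real Schwartz function whose Fourier transform is supported in $[-1,1]$ and equals $1$ near $0$. Then $B:=\kappa\rho(\kappa\,\cdot)*B_0$ satisfies
\[
\|B-B_0\|\lesssim(\ell\kappa)^{-K}+\delta\kappa^{-K}\lesssim\Lambda^{-5}.
\]
So \eqref{Ueq} holds with $B$ in place of $\mathcal B(X)$. As $\dot B_0$ has compact support, $B$ meets the hypotheses of Lemma \ref{adiabatic}, with $n=K$. That lemma gives $U=O(\Lambda^{-2}\delta)$, hence $\|Qh\|_\sH\lesssim\Lambda^{-1}\delta$. By \eqref{poly}, $\|h\|_{H^5}\lesssim\delta/T$. For large $L$ this closes the continuity argument, and the proposition follows from \eqref{elliptic} and \eqref{quadratic}.
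\end{proof}

\subsection{The encounters}
We study the solutions of Proposition \ref{reduction} with initial parameters
\begin{equation}\label{data}
p=p_0,\qquad\alpha=0,\qquad z_1=-z_2=\tfrac L2e^{\im\sigma},\qquad z_0=-\im r_0,\qquad\sigma\in\R .
\end{equation}
Here $r_0=2p_0/\mu+O(L^2)$ is the larger root of $\mu r_0^2-2p_0r_0+\gamma L^2/2=0$. All estimates below are uniform in $\sigma$.

Write $\omega_{\rm d}:=\omega_++\omega_-$ and $\omega_{\rm b}:=\omega_1+\omega_2$. Write $z_1-z_2=d\,e^{\im\varphi}$, with $\varphi$ continuous and $\varphi(0)=\sigma$. Define
\begin{gather*}
y:=\frac1{2\gamma}\int z\,\omega_{\rm b},\qquad I:=\int|z-y|^2\omega_{\rm b},\qquad\zeta:=z_0-y,\qquad r:=|\zeta|,\\
m:=\int(z-z_0)\,\omega_{\rm d},\qquad\tilde m:=\int(z-y)\,\omega_{\rm d}=m+\mu\zeta .
\end{gather*}
Let $\mathsf e(p):=E[\omega^p]$. By \ref{B1}, and since $\partial_p\omega^p$ has zero streamline averages, $\mathsf e'(p)=c(p)>0$. Set $C_*:=2\exp\big(2\pi(\mathsf e(p_1)-\mathsf e(p_0))/\gamma^2\big)$. Let $t_*=t_*(\sigma)$ be the first time at which one of the conditions
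\begin{equation}\label{exit}
p_-<p<p_1,\qquad L/2<d<C_*L,\qquad r>L^{3/2},\qquad t<T
\end{equation}
fails. We work on $[0,t_*]$, and our aim is to find $\sigma$ with $p(t_*)=p_1$.

\smallskip\emph{The orbit of the dipole.} Lemma \ref{slow} and Proposition \ref{reduction} give
\begin{equation}\label{dipole}
\dot z_0=c(p)e^{\im\alpha}+O(\mu+r^{-1}),\qquad m=\im pe^{\im\alpha}+O(\mu+r^{-1}),\qquad I=\tfrac\gamma2d^2+O(1).
\end{equation}
Let $Z:=\mu r^2+2\operatorname{Re}(\bar\zeta m)=(|\tilde m|^2-|m|^2)/\mu$. The quantity
\[
\frac12\iint|z-z'|^2\omega(z)\omega(z')=(2\gamma+\mu)\int|z-y|^2\omega-|\tilde m|^2=2\gamma(I+Z)+O(1)
\]
is conserved, and it is $O(1)$ by the choice of $r_0$. Therefore
\begin{equation}\label{moduli}
|m|^2-|\tilde m|^2=\mu\,(I+O(1)).
\end{equation}
Let $\vartheta$ be the continuous argument of $m/\tilde m$ with $\vartheta(0)=-\pi+O(\mu)$. We have
\[
\mu^2r^2=|m-\tilde m|^2=(|m|-|\tilde m|)^2+4|m||\tilde m|\sin^2(\vartheta/2).
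\]
With \eqref{moduli} this yields
\begin{equation}\label{distance}
r\asymp L^2+\mu^{-1}|\sin(\vartheta/2)|,\qquad\text{and in particular}\quad\mu\lesssim r^{-1}\lesssim L^{-2}.
\end{equation}

The self-induced velocity of the binary changes neither $y$ nor $I$. The complex conjugate of the velocity induced by the dipole is
\[
u(z):=\frac1{2\pi\im}\int\frac{\omega_{\rm d}(z')}{z-z'}=\frac1{2\pi\im}\Big(\frac\mu{z-z_0}+\frac m{(z-z_0)^2}+O(|z-z_0|^{-3})\Big).
\]
So $\dot y=O(r^{-2})$. Since $\int z\omega=(2\gamma+\mu)y+\tilde m$ is conserved, also $\dot{\tilde m}=O(r^{-2})$. Using $m=\tilde m-\mu\zeta$ and \eqref{dipole}, we obtain
\begin{equation}\label{clock}
\dot\vartheta=\mu\operatorname{Im}\Big(\frac{\zeta\,\dot{\tilde m}}{m\tilde m}-\frac{\dot\zeta}m\Big)=\mu\Big(\frac{c(p)}p+O(r^{-1})\Big).
\end{equation}
For $j=0,\frac12,1,\frac32,\dots$ let $t_j$ be the time at which $\vartheta=2\pi j$, if this occurs before $t_*$. Put $t_{-1/2}:=0$. Integer values of $j$ mark the encounters. By \eqref{distance} and \eqref{clock}, for such $j$,
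\begin{equation}\label{pass}
r\asymp L^2+|t-t_j|\quad\text{on }[t_{j-1/2},t_{j+1/2}],\qquad t_{j+1/2}-t_{j-1/2}\asymp L^7 .
\end{equation}

\smallskip\emph{The energy balance.} By Lemma \ref{slow}(ii) and Proposition \ref{reduction}, there are functions $\beta_1,\beta_2,\beta_3$, smooth near $0$ and independent of $L$, with $\beta_1(0)=\beta_2(0)=1$ and
\begin{gather*}
I=\frac\gamma2d^2\beta_1(1/d)+O(Lr^{-1}),\qquad\dot\varphi=\frac\gamma{\pi d^2}\beta_2(1/d)+O(L^{-1}r^{-1}),\\
E[\omega_{\rm b}]=-\frac{\gamma^2}{2\pi}\log d+\beta_3(1/d)+O(r^{-1}).
\end{gather*}
In particular $I(0)=I_*+O(L^{-6})$, where $I_*:=\frac\gamma2L^2\beta_1(1/L)$ does not depend on $\sigma$. Eliminating $d$, we find smooth functions $\Omega$ and $\mathsf E$ such that
\begin{equation}\label{binary}
\begin{gathered}
\dot\varphi=\Omega(I)+O(L^{-1}r^{-1}),\qquad E[\omega_{\rm b}]=\mathsf E(I)+O(r^{-1}),\\
I\Omega=\frac{\gamma^2}{2\pi}+O(L^{-1}),\qquad\frac{I\Omega'}{\Omega}=-1+O(L^{-1}),\qquad I\mathsf E'=-\frac{\gamma^2}{4\pi}+O(L^{-1}).
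\end{gathered}
\end{equation}
Moreover $E[\omega_{\rm d}]=\mathsf e(p)+O(r^{-1})$, and $\int\omega_{\rm d}G\omega_{\rm b}=O(\mu\log r+r^{-1})$. Define $\mathsf p(I)$ by $\mathsf e(\mathsf p(I))+\mathsf E(I)=\mathsf e(p_0)+\mathsf E(I_*)$, on the interval of those $I$ for which the solution lies in $\mathcal P'$. Conservation of energy gives
\begin{equation}\label{balance}
p=\mathsf p(I)+O(r^{-1}\log L),\qquad\mathsf e(p)-\mathsf e(p_0)=\frac{\gamma^2}{2\pi}\log\frac dL+O(L^{-1}).
\end{equation}
Finally, set
\[
\Theta(I):=2\pi\,\Omega(I)\,\frac{\mathsf p(I)}{c(\mathsf p(I))}.
\]
Since $I\mathsf p'=\gamma^2/(4\pi c)+O(L^{-1})$, we infer from \eqref{gamma} and \eqref{binary} that
\begin{equation}\label{twist}
-\Theta'(I)\asymp L^{-4}.
\end{equation}

For integers $j\ge0$ we introduce the moment of inertia before the $j$-th encounter and the phase of that encounter,
\[
I_j:=I(t_{j-1/2}),\qquad\phi_j:=\varphi(t_j)-\arg\tilde m(t_j)+\frac\pi2 .
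\]
Here $\arg\tilde m$ is continuous and starts near $-\pi/2$. By \eqref{clock}, both quantities are continuous in $\sigma$ as long as $t_j<t_*$. They obey an approximate twist map.

\begin{lem}\label{map}
As $L\to\infty$, uniformly in $\sigma$ and $j$,
\begin{align}
I_{j+1}-I_j&=\frac{\mathsf k(\mathsf p(I_j))}{I_j}\big(\sin2\phi_j+o(1)\big)&&\text{if }t_{j+1/2}<t_*,\label{kick}\\
\phi_{j+1}-\phi_j&=L^7\,\Theta(I_{j+1})+O(\log^2L)&&\text{if }t_{j+1}<t_*,\label{phase}
\end{align}
where $\mathsf k(p):=\dfrac{2p\gamma^4}{\pi^2c(p)^3}\exp\Big(-\dfrac{\gamma^2}{2\pi p\,c(p)}\Big)>0$.
\end{lem}
\begin{proof}
We have $\dot I=2\operatorname{Re}\int(z-y)(u(z)-u(y))\,\omega_{\rm b}$. For $|z-y|\lesssim L$,
\[
u'(z)=\frac{m}{\pi\im\zeta^3}+O(\mu r^{-2}+Lr^{-4}).
\]
Also $\int(z-y)^2\omega_{\rm b}=Ie^{2\im\varphi}+O(L)$. Hence
\begin{equation}\label{Idot}
\dot I=\frac{2I}\pi\operatorname{Im}\frac{m\,e^{2\im\varphi}}{\zeta^3}+O(L^2\mu r^{-2}+Lr^{-3}),\qquad\text{and so}\quad|\dot I|\lesssim L^2r^{-3}.
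\end{equation}
By \eqref{pass}, the error term has integral $O(L^{-3})$ over $[t_{j-1/2},t_{j+1/2}]$. The part $|t-t_j|>RL^2$ of this interval contributes $O(R^{-2}L^{-2})$.

In the rest of the computation $p$, $c$, $\alpha$, $I$ and $\Omega$ denote values at $t_j$, and $b:=I/(2p)$. At this time $m$ and $\tilde m$ have the same argument. So \eqref{dipole} and \eqref{moduli} give $\zeta(t_j)=-\im be^{\im\alpha}+O(1)$ and $\varphi(t_j)-\alpha=\phi_j+o(1)$ modulo $2\pi$. Fix $R$ and let $s:=t-t_j$ satisfy $|s|\le RL^2$. The function $m=\tilde m-\mu\zeta$ varies by $O(L^{-2})$ on this range. By \eqref{dipole} and \eqref{binary},
\[
m=\im pe^{\im\alpha}+o(1),\qquad\zeta=e^{\im\alpha}(cs-\im b)+o(L^2),\qquad\varphi=\varphi(t_j)+\Omega s+o(1).
\]
Letting first $L$ and then $R$ tend to infinity, we find
\[
I_{j+1}-I_j=\frac{2pI}\pi\operatorname{Re}\Big(e^{2\im\phi_j}\int_\R\frac{e^{2\im\Omega s}}{(cs-\im b)^3}\,ds\Big)+o(L^{-2}).
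\]
Both $\Omega$ and $b$ are positive. By the residue theorem the integral equals $-4\pi\im\,\Omega^2c^{-3}e^{-2\Omega b/c}$. Inserting \eqref{binary} and \eqref{balance}, we obtain \eqref{kick}.

On $[t_j,t_{j+1}]$, \eqref{Idot} and \eqref{pass} give $I(t)=I_{j+1}+O(L^2r^{-2})$ and $\int r^{-1}dt\lesssim\log L$. We integrate \eqref{clock}, using \eqref{balance}, and obtain
\[
t_{j+1}-t_j=\frac{2\pi}\mu\,\frac{\mathsf p(I_{j+1})}{c(\mathsf p(I_{j+1}))}+O(\log^2L).
\]
On the same interval $\dot\varphi=\Omega(I_{j+1})+O(r^{-1})$ and $\frac d{dt}\arg\tilde m=O(r^{-2})$. This proves \eqref{phase}.
\end{proof}

\subsection{Nonlinear instability}
Changing the phase of one encounter changes $I$ by about $L^{-2}$. By \eqref{twist} and \eqref{phase}, this shifts the next phase by about $L$. The single parameter $\sigma$ therefore suffices to choose all the phases.

\begin{proof}[Proof of Theorem \ref{drift}]
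We claim that, for large $L$, some $\sigma$ satisfies $p(t_*)=p_1$. Suppose not. By \eqref{distance} and \eqref{balance}, the conditions $r>L^{3/2}$ and $d<C_*L$ in \eqref{exit} cannot fail. By \eqref{balance} and \eqref{dipole}, the conditions $p>p_-$ and $d>L/2$ cannot fail while $I\ge I_*-1$. Thus, for every $\sigma$,
\begin{equation}\label{alternative}
t_*=T\qquad\text{or}\qquad I(t_*)<I_*-1 .
\end{equation}
By \eqref{distance}, \eqref{clock} and \eqref{Idot}, an increase of $\vartheta$ by at most $3\pi$ takes a time $O(L^7)$ and changes $I$ by $O(L^{-2})$. In particular $t_{1/2}<t_*$ for every $\sigma$.

Call \emph{window} any interval $[\frac\pi{12},\frac\pi4]+\pi l$ with $l\in\Z$. On a window, $\sin2\phi$ runs from $\frac12$ to $1$. We construct compact intervals $\Sigma_0\supset\Sigma_1\supset\cdots$ such that $t_{j+1/2}<t_*$ on $\Sigma_j$ and $\phi_j(\Sigma_j)$ is a window. The interval $\Sigma_0$ exists because $\phi_0(\sigma)-\sigma$ is continuous and bounded on $\R$.

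Assume that $\Sigma_0,\dots,\Sigma_j$ are given. On $\Sigma_j$, \eqref{kick} gives $I_{l+1}-I_l\gtrsim L^{-2}$ for all $l\le j$. Since $I\lesssim L^2$, it follows that
\begin{equation}\label{count}
j\lesssim L^4 .
\end{equation}
Hence $t_{j+1/2}\lesssim L^{11}$ and $I_{j+1}\ge I_0$. By \eqref{alternative}, $t_{j+3/2}<t_*$ on all of $\Sigma_j$.

The oscillation of $I_j$ over $\Sigma_j$ is $o(L^{-2})$. For $j=0$ this holds because $I_0=I_*+O(L^{-6})$. For $j\ge1$, each of $\phi_{j-1}$ and $\phi_j$ stays in one window, so \eqref{phase} and \eqref{twist} bound the oscillation by $O(L^{-3}\log^2L)$. Now $\sin2\phi_j$ takes both values $\frac12$ and $1$ on $\Sigma_j$. By \eqref{kick}, the oscillation of $I_{j+1}$ is $\gtrsim L^{-2}$. By \eqref{phase} and \eqref{twist}, that of $\phi_{j+1}$ is $\gtrsim L$. So the interval $\phi_{j+1}(\Sigma_j)$ contains a window, and by continuity some compact subinterval $\Sigma_{j+1}$ is mapped onto it.

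The construction never stops, which contradicts \eqref{count}. The claim is proved.

Given $\varepsilon$ and $n$, choose $\gamma$ so that \eqref{gamma} holds and the radial core $(f_1)_{\Phi^\circ}$ has norm less than $\varepsilon/4$ in $W^{n,1}\cap W^{n,\infty}$. For large $L$ take $\sigma$ as in the claim, and translate the solution so that $z_0(0)=0$. As $L\to\infty$, we have $\mu\to0$ and $\chi\to0$ with all derivatives. This gives the estimate at time $0$. Proposition \ref{reduction} gives the estimate at time $t_*$, with $R(z)=z_0(t_*)+e^{\im\alpha(t_*)}z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the branches of Proposition \ref{branch}. We claim that
\[
3\delta_0:=\liminf_{\epsilon\to0}\ \inf_{\omega'\in\mathcal M}\|\omega_\epsilon^{p_1}-\omega'\|_{L^2}>0 .
\]
Suppose not. By the $W^{1,4}$ bound, a subsequence of $\omega^{p_1}_\epsilon$ converges uniformly to a function $\omega_\infty$ in the $L^2$ closure of $\mathcal M$, with $\int x_2\omega_\infty=p_1$. Since $\omega_\epsilon^{p_1}$ is a rearrangement of $\omega_\epsilon^{p_\epsilon}$, the limit has the same $L^2$ and $L^\infty$ norms as $\omega_{eq}$. An $L^2$-bounded sequence in $\mathcal M$ whose radius tends to $0$ or $\infty$, or whose center escapes to infinity, tends weakly to zero. Hence $\omega_\infty\in\mathcal M$. The two norms force $|b_1|=b_2=1$, so that $|\int x\omega_\infty|=2\pi<p_1$. This contradiction proves the claim.

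Given $\varepsilon$ and $s$, fix $\epsilon$ so small that $\omega_\epsilon^{p_\epsilon}$ is within $\varepsilon/2$ of $\omega_{eq}$ in the norm of the theorem, and $\omega_\epsilon^{p_1}$ is at $L^2$ distance at least $2\delta_0$ from $\mathcal M$. Apply Theorem \ref{drift} to this branch, with $p_0=p_\epsilon$, $n=1$ and a sufficiently small tolerance. The resulting datum is within $\varepsilon$ of $\omega_{eq}$. Since $\mathcal M$ is invariant under rigid motions, $\omega(t_*)$ is at distance at least $\delta_0$ from $\mathcal M$.
\end{proof}

\end{document}
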